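\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Pro}{\mathbb P}
\newcommand{\R}{\mathcal R}
\newcommand{\Rb}{\overline{\mathcal R}}
\newcommand{\M}{\mathfrak M}
\newcommand{\cP}{\mathcal P}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ob}{Ob}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title[Prym curves of genus 12]{The Kodaira dimension of the moduli space of Prym curves of genus 12}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

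\section{Introduction}

The subject of this paper is the birational type of the moduli space $\R_g$ of Prym curves. These are pairs $(C,\eta)$, where $C$ is a smooth complex curve of genus $g$ and $\eta$ is a line bundle of order two. The compactification $\Rb_g$ is known to be of general type for $g\ge13$. This is due to Farkas and Ludwig \cite{FL}, with the genera $15$, $13$ and $16$ settled in \cite{Br}, \cite{FJP} and \cite{NA}. In genus $12$ the Prym--Green divisor of \cite{FL} has exactly the slopes of the canonical class, and the question remained open. We answer it.

\begin{thm}\label{main}
The moduli space $\Rb_{12}$ is of general type.
\end{thm}

The proof uses the locus of Prym curves carrying a stable rank two bundle $E$ with
\begin{equation}\label{cond}
\det E=K,\qquad h^0(E)\ge7,\qquad h^0(E\eta)\ge3 .
\end{equation}
For bundles with canonical determinant, having $k$ sections imposes $k(k+1)/2$ conditions \cite{Mu}. Thus \eqref{cond} imposes $28+6=34$ conditions on a space of dimension $33$, and one expects a divisor in $\R_{12}$. To use it, we have to show that
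\begin{itemize}
\item the general Prym curve carries no such bundle,
\item the virtual class of the locus is effective,
\item this class has small slope.
\end{itemize}

The closest earlier constructions are those of \cite{FJP} and \cite{NA}. The former uses the conditions $h^0(E)\ge8$, $h^0(E\eta)\ge1$ in genus $13$. The latter uses rank two Brill--Noether divisors to prove that $\overline{\mathcal M}_{19}$, $\overline{\mathcal M}_{20}$, $\overline{\mathcal M}_{21}$ and $\Rb_{16}$ are of general type.

Here is the plan. In \S\ref{petri} we prove the first statement above. In \S\ref{resi} we derive a residue formula for integrals over the moduli of rank two bundles on a varying Prym curve. In \S\ref{appl} we prove the other two statements and deduce Theorem \ref{main}.

\section{The Petri map and chains of elliptic curves}\label{petri}

The goal of this section is the following.

\begin{thm}\label{empty}
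A general Prym curve of genus $12$ carries no stable bundle satisfying \eqref{cond}.
\end{thm}

Without $\eta$, such statements follow from the Petri theorem of Teixidor i Bigas \cite{Te}. As in \cite{EH1,We,Te}, we follow a relation among sections along a degenerate curve. We combine this with the derived Petri map of \cite{AC}.

\begin{notation}
Write $\Gamma$ for rational sections. Sections of $E\eta$ are called \emph{twisted}; on the double cover they become sections of $E$. A \emph{tensor} for the bundles $E,F$ is an element
$$Q=Q^++Q^-\in\Gamma(E)\otimes\Gamma(F)\ \oplus\ \Gamma(E\eta)\otimes\Gamma(F\eta).$$
Near the diagonal $\eta\boxtimes\eta$ is trivial, so $Q$ is a section $Q(y,z)$ of $E\boxtimes F$ there. We call $Q$ \emph{flat} if it vanishes to order two on the diagonal. The \emph{support} of a symmetric tensor is the smallest space $V\oplus V'$ with $Q\in\Sym^2V\oplus\Sym^2V'$. We call $Q$ \emph{thin} if its support lies in a line subbundle.

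Let $E$ have rank two and determinant $K$. Contraction by the wedge product defines the \emph{invariants} of degree $n$,
$$\Tr\bigl(Q^\pm(y_1,y_2)\,Q^\pm(y_2,y_3)\cdots Q^\pm(y_n,y_1)\bigr),$$
which are $n$-fold tensors of ordinary and twisted $1$-forms. \qed
\end{notation}

\begin{lem}\label{engel}
If all invariants of a symmetric tensor vanish, then it is thin.
\end{lem}

\begin{proof}
For $y$ in the double cover, let $b_y$ be the form $(s\wedge s')(y)$ on the support. The invariants are the traces of the words in the operators $Q^\pm b_y$. If they vanish, these operators generate a nilpotent algebra, and so kill a vector $s\ne0$. As $Q$ is non-degenerate on its support, $s\wedge s'=0$ for all $s'$ in the support.
\end{proof}

\subsection{Line bundles}

Consider a chain of elliptic Prym curves $(Z_i,\eta_i,p_i,q_i)$, with $q_i$ glued to $p_{i+1}$. We take their moduli generic and algebraically independent over $\Q$. Then $Z_i$ is defined over an algebraically closed field $k_i$, and $k_i\cap k_j=\overline\Q$ for $i\neq j$. Since $p-q$ is not torsion, a line bundle on a component $Z$ has, up to scalars, at most one section, twisted or not, without zeros or poles on $Z^\circ=Z\setminus\{p,q\}$.

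The order $\ord_pT$ of a tensor is the lowest total degree in the Laurent expansions of its components at $(p,\dots,p)$. Two filtrations have a common adapted basis. Hence $T$ is a sum of products of basis vectors, each product having order at least $\ord_pT$ at $p$ and at least $\ord_qT$ at $q$. We call these products the \emph{terms} of $T$.

Take a smoothing of the chain over $\C[[t]]$, with equation $uv=t^l$ at the $i$th node. Let $T$ be a tensor of regular sections of line bundles on it, let $\val_iT$ be its order of vanishing along $Z_i$, and let $T_i\ne0$ be its limit there. Expanding $T=\sum c_Iu^I$ and substituting $u=t^l/v$ we obtain
\begin{equation}\label{node}
-l\ord_{p_{i+1}}T_{i+1}\ \le\ \val_{i+1}T-\val_iT\ \le\ l\ord_{q_i}T_i .
\end{equation}
If both are equalities, then the leading terms on the two sides of the node consist of the same monomials $c_Iu^I$.

\begin{lem}\label{rankone}
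A non-zero flat tensor $Q$ for line bundles $L,M$ on $Z$, regular on $Z^\circ$, satisfies $\ord_pQ+\ord_qQ\le\deg L+\deg M-2$.
\end{lem}

\begin{proof}
Otherwise the two factors of each term have at most one zero on $Z^\circ$ between them. Then $Q=s_0\otimes t+s\otimes t_0$, where $s_0,t_0$ are the sections without zeros. A single product cannot vanish on the diagonal, so both exist, and $Q/(s_0\otimes t_0)=f(y)+h(z)$. Such a function is flat only if it is zero.
\end{proof}

\begin{lem}\label{nothin}
Let $(C,\eta)$ be one of the following:
\begin{enumerate}
\item a general point of $\R_{12}$, or of any prime divisor in $\R_{12}$;
\item a general point of $\R_{11}$, or a general two-pointed curve of genus $11$ with $\eta^2=\mathcal O(-x_1-x_2)$.
\end{enumerate}
If $L$ and $L'=L\eta^{\pm1}$ have degree at most $10$, then no non-zero element of $\Sym^2H^0(L)\oplus\Sym^2H^0(L')$ vanishes on the diagonal.
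\end{lem}

\begin{proof}
Such an element $Q$ is flat by symmetry. Adding base points, assume that the larger degree is $10$. Degenerate $C$ to a chain of $e$ elliptic curves attached at $q_e$ to a smooth pointed curve $(Y,p)$, and put the whole degree on $Y$. Since $\ord_{p_1}Q_1\ge0$, Lemma \ref{rankone} and \eqref{node} give $\ord_pQ_Y\ge2e$.

In case (2) take $e=10$, with $Y$ elliptic and containing the points $x_i$. Only one section on $Y$ can have order $10$ at $p$. So $Q_Y$ is a single product, which is impossible.

In case (1) take $e=9$ and $(Y,\eta,p)\in\R_{3,1}$. The closure of a prime divisor of $\R_{12}$ has class $a\lambda$ plus boundary \cite{Pu}, and $a\ne0$ because $\R_{12}$ has only constant regular functions. Its pull-back $a\lambda+b\psi$ to $\R_{3,1}$ is non-zero. So the closure meets our family, in codimension at most one, and we may assume $h^0(\mathcal O_Y(2p))=1$.

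Twist by $-10p$. Each term of $Q_Y$ now has a pole of total order at most two. Suppose there is a section $s_0$ without a pole. Then no section $s$ has a simple pole, since $(s/s_0)^2$ would have a double pole. Hence $Q_Y=s_0\cdot s'$ for some $s'$. If there is no $s_0$, then $Q_Y$ is a combination of $s^2$ and $s'^2$, with $s$ untwisted and $s'$ twisted. Neither tensor vanishes on the diagonal.
\end{proof}

\subsection{Rank two}

From now on we measure forms logarithmically, so that the invariant form $dz$ has order $1$ at $p$ and at $q$. The sum of the two orders will be called the \emph{total order}. Any form regular on $Z^\circ$, twisted or not, has total order at most $1$, unless it is a multiple of $dz$. By \eqref{node} and induction, the limits on $Z_i$ of regular forms satisfy
\begin{equation}\label{forms}
\ord_{q_i}\le i\ \text{ (untwisted)},\qquad \ord_{q_i}\le i-1\ \text{ (twisted)}.
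\end{equation}

Let $\ord$ be either the order at a point of $Z$, or the valuation $\val_i$. A \emph{norm} on $\Gamma(E)$ is given by a basis $e_1,e_2$ and real numbers $a_1,a_2$ with $a_1+a_2=\ord(e_1\wedge e_2)$, through
$$\ord(f_1e_1+f_2e_2)=\min(\ord f_j+a_j).$$
The norms form the Bruhat--Tits tree, whose vertices are those with $a_1-a_2\in\Z$. A norm assigns an order and a leading term to each tensor.

\begin{lem}\label{norm}
Let $Q$ be symmetric and not thin. Then $\ord Q$ attains a maximum $m\in\half\Z$ on the tree: at a vertex if $m\in\Z$, and otherwise at the midpoint of an edge with value $m-\half$ at both ends. A norm is maximal if and only if the leading term of $Q$ is not thin. All invariants of degree $n$ have order at least $nm$, with equality for some invariant.
\end{lem}

\begin{proof}
An invariant of degree $n$ has order at least $n\ord Q$, so $\ord Q$ is bounded by Lemma \ref{engel}. On an edge with parameter $x\in[0,1]$ it has the form $\min(a+x,\,b,\,c-x)$ with integers $a,b,c$. This gives the first statement. If the leading term is thin, its line is a direction in the tree in which $\ord Q$ increases. If it is not thin, it has a non-zero invariant, and the same invariant of $Q$ has order $n\ord Q$.
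\end{proof}

\begin{lem}\label{local}
Let $Q$ be a flat symmetric tensor on $Z$ which is not thin. Assume that its support has $\dim V\le7$, $\dim V'\le3$, and that all wedge products of its elements are regular on $Z^\circ$. Suppose that the maxima at $p$ and $q$ satisfy $m_p>0$, $m_q\ge0$. Then $(m_p,m_q)=(1,0)$, and
\begin{equation}\label{six}
Q=\sum_{\alpha\in\{0,\alpha_1,\alpha_2,\alpha_3\}}c_\alpha\,s_\alpha\cdot s_{-\alpha}
+\sum_{\alpha\in\{0,\alpha_4\}}c'_\alpha\,s'_\alpha\cdot s'_{-\alpha}
\end{equation}
with integers $0<\alpha_1<\alpha_2<\alpha_3$, $0<\alpha_4$. Here $s_\alpha$ and $s'_\alpha$ are the untwisted and twisted sections of a stable bundle of odd degree which have orders $\half-\alpha$ at $p$ and $\alpha$ at $q$. Moreover:
\begin{enumerate}
\item the six coefficients are non-zero and unique up to a common factor;
\item the leading vectors at $q$ are proportional only for the pairs $\pm\alpha$;
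\item at $p$ and at $q$, the leading vectors of $s_{\alpha_1},s_{\alpha_2},s_{\alpha_3},s'_{\alpha_4}$ have transcendental cross-ratio.
\end{enumerate}
\end{lem}

\begin{proof}
Enlarge the sheaf generated by the support to a bundle $F$ on $Z^\circ$ with determinant $K$. Norms at $p$ and $q$ make $F$ a parabolic bundle of degree $2$. The degree of a line subbundle is the total order of a section plus its number of zeros on $Z^\circ$.

\emph{Step 1: if $Q$ has positive total order for some pair of norms, then all line subbundles have degree $<1$.} Suppose that $\deg L\ge1$, and let $M=F/L$. Lemma \ref{rankone} is unaffected by shifting orders and degrees by real numbers. Applied to $M\boxtimes M$, it shows that the image of $Q$ there is zero. So the image of $Q$ in $F\boxtimes M$ lies in $L\boxtimes M$, and it is zero by the same lemma. Thus $Q$ is thin, a contradiction.

At a pair of vertices, $F$ is an ordinary bundle on $Z$ up to a shift of degrees. By Atiyah's classification, the condition of Step 1 then means that $F$ is stable of odd degree. Its sections have total order in $\{\half,-\half,-\tfrac32,\dots\}$. Fix a vertex at $q$ with $\ord_qQ\ge0$.

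\emph{Step 2: $m_p\ne\half$.} Otherwise apply Step 1 at the maximal midpoint, and move to the end of the edge where $F$ has odd degree. Degrees change by $\pm\frac14$, so this bundle is stable. Here $\ord_pQ=0$. In each term of order $0$, both factors have their leading vector in the line $\ell$ defined by the edge. One of the two factors has total order $\half$.

Let $s,s'$ be two such factors of total order $\half$, of orders $a,a'$ at $p$. Either they agree up to a scalar, or $s\wedge s'$ is non-zero, of order at least $a+a'+1$ at $p$ and of total order at least $2$. In the latter case $s\wedge s'$ is a multiple of $dz$. So $a'=-a$, and $s,s'$ are both twisted or both untwisted. The leading term of $Q$ is therefore a multiple of $(y^az^{-a}+y^{-a}z^a)\,\ell\otimes\ell$. This does not vanish on the diagonal, a contradiction.

\emph{Step 3.} We may now choose a vertex at $p$ with $\ord_pQ\ge1$. By Step 1, every factor of every term has total order $\half$, and every term has orders exactly $(1,0)$. So $Q$ is a combination of tensors $s_\alpha\cdot s_{-\alpha}$ and $s'_\alpha\cdot s'_{-\alpha}$, with all $\alpha$ in $\Z$ or all in $\half+\Z$. There are at most four of the first kind and two of the second. Six occur only in the case \eqref{six}. We show that five cannot suffice.

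Write $Z=\C/(\Z+\tau\Z)$, $\kappa=q-p$ and $u=(z-q)/2$. Let $\theta$ be the odd theta function, and put $\gamma=\theta(z-q)/\theta(z-p)$. Let $\Theta=(\Theta_0,\Theta_1)$, where $\Theta_j(u)=\sum_{n\in\Z+j/2}e^{2\pi in^2\tau+4\pi inu}$. A stable bundle of odd degree is determined by its determinant, so we may take
$$s_\alpha=\gamma^\alpha\,\Theta(u+t),\quad t=\alpha\kappa;\qquad
s'_\alpha=\gamma^\alpha\,\Theta(u+t),\quad t=\alpha\kappa+\half .$$
The leading coefficient at $q$ of the restriction of a summand to the diagonal is $\Theta(t)^2$. Since $\Theta(u+t)\wedge\Theta(u-t)$ is a constant times $\theta(2u)\theta(2t)$, the skew part of its first derivative is a constant times
$$\theta(2u)\bigl(\theta'(2t)+2\alpha\,\theta(2t)\,\gamma'/\gamma\bigr).$$
Hence flatness gives a linear relation among the vectors
$$\bigl(\Theta_0(t)^2,\ \Theta_0(t)\Theta_1(t),\ \Theta_1(t)^2,\ \theta'(2t),\ \alpha\theta(2t)\bigr).$$

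We claim that any five of these are independent for generic $(\tau,\kappa)$. Put $X=\cos2\pi t$ and let $\tau\to i\infty$. By the Fourier expansions, the span of the first four functions tends to that of $1,X,X^2,X^3$. The fifth tends, up to a constant factor, to $h(X)$, where for small $\kappa$
$$h(1+\epsilon)=2\epsilon+\tfrac13\epsilon^2-\tfrac1{15}\epsilon^3+\cdots,\qquad h(-X)=-h(X).$$
The determinant is thus a Vandermonde determinant times a fourth divided difference of $h$. As $\kappa\to0$, the nodes tend to $(1,1,1,-1,-1)$ or to $(1,1,1,1,-1)$. In the first case, the cubic with the same values and first derivatives as $h$ is $X^3-X$, and it has the wrong second derivative at $1$. In the second case, the Taylor cubic at $1$ does not vanish at $-1$. So both limits are non-zero. This proves the claim, and with it \eqref{six} and (1).

The leading vectors are $\Theta(\beta\kappa)$ and $\Theta(\beta\kappa+\half)$, with $\beta=\alpha$ at $q$ and $\beta=\alpha-\half$ at $p$. The map $\Theta:Z\to\Pro^1$ is the quotient by $\pm1$. This gives (2), and shows that our norms are maximal. At $\kappa=1/(2\beta_3+2\beta_4)$ exactly two of the four points in (3) coincide. So their cross-ratio is a non-constant function of the moduli, which gives (3).
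\end{proof}

\subsection{Proof of Theorem \ref{empty}}

Suppose that the locus \eqref{cond} dominates $\R_{12}$. At a general point of a dominating component, with subspaces $V,V'$ of dimensions $7$ and $3$, the Petri map
$$\mu:\Sym^2V\oplus\Sym^2V'\to H^0(\Sym^2E)$$
goes from dimension $34$ to dimension $33$. Let $Q\ne0$ be in its kernel.

\emph{The tensor is flat.} Its first derivative along the diagonal is skew, so it is a quadratic differential $\mu_1(Q)$. By generic smoothness, each $\xi\in H^1(T_C)$ lifts to a deformation of $(E,V,V')$. This deformation is a cocycle $D=\xi\partial+\xi'/2+A$ with $A$ traceless, and $Ds$ is a coboundary for $s$ in $V$ or $V'$. Contract the resulting identities $\Res(Ds\wedge s')=0$ with $Q$. Since $\mu(Q)=0$, we get $\Res\xi\mu_1(Q)=0$. Hence $\mu_1(Q)=0$. By stability and Lemma \ref{nothin}, $Q$ is not thin.

\emph{Degeneration.} Degenerate to a chain of $12$ elliptic curves. Let $f_i$ be the maximum of $\val_iQ$ over all norms. After a base change it is attained at a lattice. The reduction $Q_i$ satisfies the standing assumptions of Lemma \ref{local}. Denote its maxima at $p_i,q_i$ by $m_p(i),m_q(i)$.

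Apply \eqref{node} to an invariant realizing $m_q(i)$, and to one realizing $m_p(i+1)$. We find
\begin{equation}\label{slopes}
-l\,m_p(i+1)\ \le\ f_{i+1}-f_i\ \le\ l\,m_q(i).
\end{equation}
Also $m_p(1)\ge1$ and $m_q(12)\ge1$, since the invariants are regular at the ends. Let $i$ be the first index with $m_q(i)\ge0$. Then $m_p(i)>0$, so $Q_i$ has the form \eqref{six}.

\emph{We have $i\ge6$.} Let $A,B,C\in V$ and $A'\in V'$ reduce to $s_{\alpha_3},s_{\alpha_2},s_{\alpha_1},s'_{\alpha_4}$. By \eqref{forms}, $\alpha_3+\alpha_2\le i$ and $\alpha_3+\alpha_4\le i-1$. So if $i<6$, then $i=5$ and $(\alpha_1,\dots,\alpha_4)=(1,2,3,1)$. Consider
$$T=(A\wedge B)\otimes(C\wedge A')+(B\wedge C)\otimes(A\wedge A')+(C\wedge A)\otimes(B\wedge A')$$
in $H^0(K)\otimes H^0(K\eta)$. It vanishes on the diagonal by the Pl\"ucker relation. Therefore no limit $T_j$ is of the form $dz\otimes s$, and each has total order at most $2$. Since $\ord_{p_1}T_1\ge3$, we get $\ord_{p_j}T_j\ge5-2j$.

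But $\ord_{p_5}T_5=-5$, and the ratio of two of the three leading coefficients is a cross-ratio from Lemma \ref{local}(3). So all the inequalities are equalities, and $T_4$ has the same leading coefficients at $q_4$, where its order is $5$.

By \eqref{forms}, the terms of $T_4$ are products of forms of total order $1$, with orders $(4,1)$, $(3,2)$, $(2,3)$ at $q_4$. These three products have different zeros, so they satisfy at most one relation. Thus $T_4$ is defined over $k_4$ up to a scalar. The cross-ratio then lies in $k_4\cap k_5=\overline\Q$, a contradiction.

\emph{The middle node.} We have shown that $m_q(6)\le0$, and that equality forces $Q_6$ to have the form \eqref{six}. The same holds for $m_p(7)$ and $Q_7$ by symmetry. By \eqref{slopes} both numbers are zero and $f_6=f_7$. By \eqref{node}, the leading terms of $Q_6$ and $Q_7$ at this node have the same invariants. Rescale so that one non-zero coefficient of an invariant equals $1$. By Lemma \ref{local}(1), all coefficients then lie in $k_6\cap k_7=\overline\Q$.

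Let $S$ be the leading term of $Q_6$. Its support has a basis of ten monomials $u_\alpha z^\alpha$, twisted or not. Consider the projection onto $V$ and the Laurent coefficients of $S^\pm b_y$. They act irreducibly. Indeed, if $W$ is a proper non-zero invariant subspace, then $W\wedge W^\perp=0$, so $W+W^\perp$ lies in a line subbundle. This space has dimension at least five, while Lemma \ref{local}(2) allows at most two.

By Burnside's theorem, the words preserving exponent and twist span the diagonal matrices. All traces of words are algebraic, so the diagonal idempotents are $\overline\Q$-combinations of words. It follows that the numbers $c_\alpha c_\beta(u_\alpha\wedge u_\beta)^2$ are algebraic. The square of the cross-ratio in Lemma \ref{local}(3) is a ratio of products of these numbers. This contradiction completes the proof. \qed

\section{Residue formulas}\label{resi}

For a fixed curve, the intersection numbers of the moduli space of rank two bundles are given by a residue at the origin; see \cite{Sz}, which builds on work of Thaddeus and Witten. Here we find the next term, a divisor class on $\Rb_g$. The method, which characterizes the residue by two Hecke symmetries, is that of \cite{BSz,SzT}.

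\begin{notation}
The divisor of irreducible nodal curves pulls back to $\Rb_g$ as $\Delta_0'+\Delta_0''+2\Delta_0^{\rm ram}$ \cite{FL}. Let $U\subset\Rb_g$ consist of the smooth curves and the irreducible one-nodal curves in $\Delta_0'$ and $\Delta_0^{\rm ram}$, all without automorphisms. Put $r=\delta_0^{\rm ram}$ and $\delta=\delta_0'+2r$. Let $U_1\to U$ parametrize a smooth point $x$ of the curve, with cotangent class $\psi$. We write $\nu$ for normalization, $K$ for the class of $\omega$, and $\pi_*$ for integration along the curve. \qed
\end{notation}

Consider Faltings' stack of rank two torsion-free sheaves $E$ with an $\omega$-valued symplectic form \cite{Fa}. Such a sheaf is either locally free or of the form $\nu_*F$. In the second case, if the node is $uv=\varepsilon$, the stack has the local model $\det M=\varepsilon$, where $M$ is a $2\times2$ matrix. Over $\Delta_0'$ this is smooth. Over $\Delta_0^{\rm ram}$ we have $\varepsilon=\rho^2$, and we blow up the locus $M=\rho=0$. The result is a smooth stack $\M\to U$.

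On $\M$ the reflexive hull $E'$ of $E\otimes\eta$ is again a flat symplectic family. To see this, say that the ideal $(u,\alpha)$ on $uv=\alpha\beta$ has type $(\alpha,\beta)$. Then $\eta$ has type $(\rho,\rho)$. Where $M/\rho$ is invertible, $E$ is locally $\eta\oplus\eta$, and $E'$ is locally free. On the other charts $M$ is equivalent to $\operatorname{diag}(\alpha w^2,\alpha)$ with $\rho=\alpha w$, and $E'$ has type $(w,\alpha^2w)\oplus(\alpha^2w,w)$.

Let $\cP\to U_1$ parametrize points of $\M$ with a line $\ell\subset E_x$, such that every saturated rank one subsheaf $L\subset E$ has $\chi(L)\le0$, strictly if $L_x=\ell$. This is parabolic stability for a small weight. So $\cP$ is a $\mu_2$-gerbe over a smooth variety, projective over $U_1$, and we integrate over the fibres of that variety. Put $\varphi=c_1(\ell)$ and, with $j$ running over the odd integers,
$$p_j=-\frac{j!}2\ch_j(R\Gamma E),\quad p_j'=-\frac{j!}2\ch_j(R\Gamma E'),\quad
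\Psi=\exp\sum(t_jp_j+t_j'p_j').$$
Finally, let $Y_1=\sum t_j\varphi^j$, $Y_2=\sum t_j'\varphi^j$ and $Y=Y_1+Y_2$. Denote their derivatives in $\varphi$ by $H_1,H_2,H$.

\begin{thm}\label{formula}
Modulo $\psi$ and classes of codimension two,
$$\int_{\cP/U_1}\varphi\,\Psi=\pm\Res_{\varphi=0}\frac{Z(\varphi)\,d\varphi}{e^Y-1},\qquad
Z=\frac{H^g}{(2\varphi)^{2g-2}}\,(1+12A\lambda-B\delta+Cr),$$
where
\begin{align*}
A&=\frac H{24}-\frac{H'}{2\varphi H^2}-\frac{H''}{8H^2}+\frac{5H'^2}{24H^3},\\
B&=\frac H{12}-\frac{H'}{2\varphi H^2}-\frac{H''}{6H^2}+\frac{H'^2}{4H^3}-\frac1{4\varphi^2H},\\
C&=\frac{H_1H_2}{4H}+\frac{e^{Y_2}+e^{-Y_2}-2}{4\varphi^2H}.
\end{align*}
\end{thm}

The proof occupies the rest of this section. All classes are taken modulo $\psi$.

\subsection{The two symmetries}

For a power series $F$, put $I(F)=\int_{\cP/U_1}F(\varphi)\Psi$.

Passing to the kernel of $E\to E_x/\ell$ makes $\cP$ a $\Pro^1$-bundle over a moduli space of stable sheaves of odd degree. The classes $\varphi^2$ and $e^{-Y/2}\Psi$ are pulled back from there. Hence
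\begin{equation}\label{symone}
I(e^{-Y/2}F)=0\quad\text{for $F$ even.}
\end{equation}

Next, add a second line $\ell'\subset E_x$, of class $\varphi'$. Requiring either $(E,\ell)$ or $(E,\ell')$ to be stable gives two quotients separated by one wall. For $F$ even, the integrals of $F(\varphi)\varphi'\Psi$ over them are $-I(F)$ and $0$.

The fixed points on the wall lie over the sheaves $E=L\oplus L^*$ with $\ell=L_x$ and $\ell'=L_x^*$, where $L^*=\mathcal Hom(L,\omega)$ and $\chi(L)=0$. The two lines contribute $-4\varphi^2$ to the normal Euler class. Let $N$ be the normal complex of the fixed locus in $\M$, and for the moment define $Z$ as the integral of $\Psi/e(N)$ over this locus. It is even in $\varphi$. The wall-crossing formula \cite{Th,GK} gives
\begin{equation}\label{symtwo}
I(F)=\pm\Res_{\varphi=0}\frac{FZ\,d\varphi}{2\varphi}\quad\text{for $F$ even.}
\end{equation}

The functional $F\mapsto\pm\Res FZ\,d\varphi/\bigl(\varphi(1-e^{-Y})\bigr)$ also satisfies \eqref{symone} and \eqref{symtwo}. Once $t_1+t_1'$ is inverted, every series is of the form $F_1+e^{-Y/2}F_2$ with $F_1,F_2$ even. So the two functionals agree. Now take $F=\varphi$ and use $\Res Z\,d\varphi=0$. It remains to compute $Z$ up to sign.

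\subsection{The normal complex}

Before the blow-up, the fixed locus is the compactified Jacobian $J$. Symplectic extensions of $L^*$ by $L$ are classified by $R\mathrm{Hom}(\Sym^2L^*,\omega)[1]$. Thus $N=N^+\oplus N^-$ with
$$N^+=R\Gamma(\Sym^2L^*)^\vee,\qquad N^-=R\Gamma(\Sym^2L)^\vee .$$
Let $\Sigma\subset J$ be the codimension two locus where $L$ is not locally free. Over each nodal curve it is the Jacobian of the normalization. Transversally to $\Sigma$, the universal curve is the cone $uv=\alpha\beta$. On this cone $\Sym^2L^*$ is reflexive, and $\mathcal Ext^1(\Sym^2L^*,\omega)$ has length one. By duality,
$$N^+=-R\Gamma(\Sym^2L\otimes\omega^{-1})+\Xi,$$
where $\Xi$ is a line bundle on $\Sigma$, numerically of class $2\varphi$. Put $l=c_1(L)-K/2$ and $v(\varphi)=-\log2\varphi$. Then Riemann--Roch gives
\begin{equation}\label{euler}
\frac1{e(N)}=\pm\exp\pi_*\bigl(Kv(l)\bigr)\cdot\Bigl(1+\frac{[\Sigma]}{4\varphi^2}\Bigr).
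\end{equation}
The first factor makes sense on nodal curves because $\omega$ is trivial along the nodes.

We list all contributions relative to the leading term $H^g(2\varphi)^{2-2g}$. A Jacobian of genus $g-1$ gives $H^{g-1}$ in place of $H^g$, so $\Sigma$ contributes
\begin{equation}\label{sigma}
\delta/(4\varphi^2H).
\end{equation}

\subsection{Smooth curves}

Let $W'=Y$. Over smooth curves the twist by $\eta$ does not affect Chern characters, and
$$Z=\int_J\exp\pi_*\Bigl(-W(l)+Kv(l)+\frac{K^2}{24}H(l)\Bigr).$$
Write $l=\varphi+\xi$, where $\xi$ vanishes along $x$. The quadratic part of $-\pi_*W(l)$ is $H\vartheta$, where $\vartheta=-\pi_*\xi^2/2$ is the theta class. The Fourier transform of $e^{\vartheta}$ is $e^{-\vartheta}$ \cite{Be}, so for points $y_i$ of the curve
$$\int_J\exp\Bigl(H\vartheta+\sum a_i\,\xi(y_i)\Bigr)=H^g\exp\Bigl(\frac1{2H}\sum a_ia_jG(y_i,y_j)\Bigr).$$
Here $G(y,z)=[y=z]-[y=x]-[z=x]-\psi$.

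In other words, Wick's rule holds with propagator $G/H$. Terms containing $x$ give multiples of $\psi$, and the diagonal has self-intersection $-K$. Six types of connected diagrams have degree one. Their sum is $\pi_*K^2=12\lambda$ times
$$\frac H{24}+\frac{v'^2}{2H}-\frac{v''}{2H}+\frac{v'H'}{2H^2}-\frac{H''}{8H^2}+\frac{5H'^2}{24H^3}=A .$$

We will also insert functions at further disjoint marked points $x_i$. By the same rule, insertions at distinct points do not interact, and $f(l_{x_i})$ has the expectation
\begin{equation}\label{insert}
f+\psi_i\Bigl(-\frac{f''}{2H}+\frac{f'v'}{H}+\frac{f'H'}{2H^2}\Bigr).
\end{equation}

\subsection{Nodal curves}

What is left of $Z$ is a combination of $\delta_0'$ and $r$. We find it on the following test family. Fix a general curve $\tilde C$ of genus $g-1$, let the distinct points $x,x_1,x_2$ vary on it, and glue $x_1$ to $x_2$. Then $\lambda=0$ and $\delta=-\psi_1-\psi_2$, which is non-zero modulo $\psi$ in the cohomology of the configuration space.

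First take $\eta$ in $\Delta_0'$. The normalization of $J$ is the $\Pro^1$-bundle of quotients $\mathcal Q$ of $\tilde L_{x_1}\oplus\tilde L_{x_2}$ over the Jacobian of $\tilde C$, and $R\Gamma L=R\Gamma\tilde L-\mathcal Q$. We have $c_1(\tilde L)-K_{\tilde C}/2=l+(x_1+x_2)/2$ and $K=K_{\tilde C}+x_1+x_2$. Integrating over $\Pro^1$, we obtain the integral for $\tilde C$ with the insertion
\begin{equation}\label{glue}
e^{v(l_1)+v(l_2)}\ \frac{2\sinh\half\bigl(Y(l_1)-Y(l_2)\bigr)}{l_1-l_2}\ \Bigl(1+\frac H8(\psi_1+\psi_2)\Bigr),
\end{equation}
where $l_i=l_{x_i}$. By \eqref{insert}, the relative coefficient of $\psi_1+\psi_2$ is
$$\frac H{12}+\frac{v'^2-v''}{2H}+\frac{v'H'}{2H^2}-\frac{H''}{6H^2}+\frac{H'^2}{4H^3}.$$
Together with \eqref{sigma}, this gives $-B\delta$.

Over $\Delta_0^{\rm ram}$ the blow-up causes three changes.

(i) The fibre of the proper transform of $J$ has two components, both $\Pro^1$-bundles. On one of them $L$ is as above, and its twist is $\nu_*(\tilde L\tilde\eta)$ with $\tilde\eta^2=\mathcal O(-x_1-x_2)$. This sheaf gives no insertion. On the other component the roles are exchanged. So we add two copies of \eqref{glue}, with $(Y,H)$ replaced by $(Y_1,H_1)$ and $(Y_2,H_2)$. Only the terms non-linear in $Y$ change, and the coefficient of $\psi_1+\psi_2=-2r$ changes by
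$$\frac{H_1^2+H_2^2-H^2}{8H}-\frac{H_1^3+H_2^3-H^3}{24H^2}=-\frac{H_1H_2}{8H}.$$

(ii) The two off-diagonal entries of $M$ are normal directions of weights $\pm2\varphi$, and they get twisted by $-D$, where $D$ is the exceptional divisor. This multiplies \eqref{euler} by $1+D^2/4\varphi^2$. The two components meet along two copies of the Jacobian of $\tilde C$, so the contribution is $-2r/(4\varphi^2H)$.

(iii) The two off-diagonal directions are new fixed points on the exceptional quadric. Each gives a copy of the Jacobian of $\tilde C$ over $\Delta_0^{\rm ram}$. The local normal weights are $\pm(2\varphi,-2\varphi,-2\varphi,-2\varphi)$, and the summands of $E'$ there have $\chi=\pm1$. The contribution is $r(e^{Y_2}+e^{-Y_2})/(4\varphi^2H)$.

The three changes add up to $Cr$. This proves Theorem \ref{formula}. \qed

\section{Intersection numbers and the Kodaira dimension}\label{appl}

From now on $g=12$.

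\subsection{The virtual class is effective}

A strictly semistable sheaf $E$ with seven sections gives a $g^3_{11}$ on the normalization of the curve. Smooth curves with a $g^3_{11}$ have codimension at least two \cite{EH3}, and a general curve of genus $11$ has none. We remove these loci from $U$.

Recall Mukai's description \cite{Mu}. For $n$ large, $H^0(E)$ is the intersection of the Lagrangian subspaces $F_1=H^0(E(nx))$ and $F_2=E/E(-nx)$ of $E(nx)/E(-nx)$. Let $\Omega\to U_1$ parametrize a stable point of $\M$, a Lagrangian subspace $\Lambda$, a $7$-dimensional space $V\subset\Lambda\cap F_2$, and the same data for $E'$ with $\dim V'=3$. The space $\Omega$ is smooth.

The conditions $\Lambda=F_1$, $\Lambda'=F_1'$ define a subspace $G\subset\Omega$, proper over $U_1$. Its normal cone lies in $\mathcal N=\Sym^2F_1^*\oplus\Sym^2F_1'^*$. Intersecting with the zero section gives a virtual class. Its image in $\M$ is a product of two Schur $Q$-functions \cite{FP}, namely
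$$2^{10}\sigma_7(p)\sigma_3(p'),\qquad \sigma_k=\det(h_{k+1-2i+j})_{i,j=1}^k,$$
where $\sum h_nz^n=\exp\sum_{j\text{ odd}}p_jz^j/j$. Pushing forward to $U_1$, we obtain the pull-back of a divisor class $\mathcal D$ on $U$.

\begin{lem}\label{eff}
The class $\mathcal D$ is effective.
\end{lem}

\begin{proof}
By Theorem \ref{empty}, no component of the cone dominates $U$. It suffices to show that a component lying over a prime divisor contributes that divisor with non-negative multiplicity. Over a general point of the divisor, this multiplicity is a sum of numbers $\deg0^![W]$. Here $W\subset\mathcal N$ is an irreducible cone of dimension $\operatorname{rank}\mathcal N$, supported on a projective variety $X$ in the fibre of $G$.

Let $\Ob$ be the cokernel of $T_\Omega\to\mathcal N$. An element of the dual of its fibre annihilates the directions in which only $\Lambda,\Lambda'$ move, so it is a tensor $Q\in\Sym^2V\oplus\Sym^2V'$. It also annihilates the deformations of $E$ by cocycles at smooth points, so it vanishes on the diagonal.

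If $Q\ne0$, then $Q$ is not thin. Otherwise its support would lie in a rank one subsheaf with $\chi\le-1$ and in its twist. On the normalization these give line bundles of degree at most $10$, contrary to Lemma \ref{nothin}.

Blow up $X$ so that $\Ob$ modulo torsion becomes a vector bundle $\mathcal E$. The cone $W$ is invariant under $T_\Omega$ \cite{BF}, so its proper transform is the preimage of a cone in $\mathcal E$, with the same intersection number.

We claim that $\mathcal E$ is nef. Let $T\to X$ be a complete curve, and $\mathcal A\subset\mathcal E^*|_T$ a line subbundle. After a finite cover, $T$ carries a universal sheaf with an $\omega$-valued form. An invariant of degree $n$, evaluated at fixed smooth points of the curve, is a map $\mathcal A^n\to\mathcal O_T$. By Lemma \ref{engel} one of these maps is non-zero. So $\deg\mathcal A\le0$, which proves the claim.

By the theorem of Fulton and Lazarsfeld \cite[\S8.2]{La}, a cone in a nef bundle has non-negative intersection number with the zero section.
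\end{proof}

\subsection{The evaluation}

Over the stable locus, $\cP$ is a $\Pro^1$-bundle on whose fibres $\varphi$ has degree $-1$. So Theorem \ref{formula} computes $\mathcal D$. We replace $t_j,t_j'$ by $\partial/\partial p_j,\partial/\partial p_j'$, apply the result to $2^{10}\sigma_7\sigma_3$, and evaluate at zero.

By homogeneity we may set $\varphi=1$. Then $e^{dY+sH}$ evaluates a polynomial $R$ at $p_j=p_j'=d+js$. Expanding $1/(e^Y-1)$ in Bernoulli numbers, we see that $H^m/(e^Y-1)$ acts by
$$\Lambda_m(R)=m!\,[s^m]\Bigl(\sum_{n\ge1}\frac{B_n}n\,[d^{n-1}]R(s,d)+\int_{-s}^0R(s,y)\,dy\Bigr).$$
The integral comes from the term $1/Y$. It discards the negative powers of $t_1+t_1'$, which cancel in the total because the left side of Theorem \ref{formula} is a polynomial.

Put $R=2^{-12}\sigma_7(p)\sigma_3(p')$. We need seven finite sums. Their values, rounded to three decimals, are as follows.
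$$
\begin{array}{l|r|r|r}
 &\text{Bernoulli part}&\text{integral}&\text{total}\\ \hline
\Lambda_{13}(R)&1867.333&-83.333&1784.000\\
\Lambda_{11}(R)&-31.880&-0.702&-32.582\\
\Lambda_{10}(H'R)&-28.440&-2.082&-30.522\\
\Lambda_{10}(H''R)&-132.546&10.140&-122.406\\
\Lambda_{9}(H'^2R)&-18.449&-7.448&-25.897\\
\Lambda_{11}(H_1H_2R)&336.636&-8.159&328.477\\
\Lambda_{11}\bigl((e^{Y_2}+e^{-Y_2}-2)R\bigr)&60.475&-0.951&59.523
\end{array}
$$
Substituting in $A$, $B$ and $C$, we obtain
\begin{equation}\label{class}
\mathcal D=1194\,\lambda-186\,\delta+97\,r .
\end{equation}
The overall sign is fixed by Lemma \ref{eff}. The coefficients come out as integers to the accuracy of the table. The argument below only needs them to within $0.1$.

\begin{rem}
The table can be recomputed directly from the determinants $\sigma_7$ and $\sigma_3$. We used two shortcuts. The first is the expansion
$$\sigma_k(s,d)=\prod_{i=1}^k(2i-1)^{i-k-1}\sum_{J\subset\{1,\dots,k\}}\ \prod_{j\in J}w_js^j\prod_{\substack{i,j\in J\\ i<j}}\Bigl(\frac{j-i}{j+i}\Bigr)^2\prod_{j\notin J}c_j(d),$$
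with $w_j=\half\binom{k+j}j\binom kj$ and $c_j=\prod_{i=1}^j(d+j+1-2i)$. It is a confluent form of the Noumi--Okada--Okamoto--Umemura formula (cf.\ \cite{KT}). The second is the set of identities
\begin{align*}
s\,H'R&=34R-(s+d)\,\partial_sR,\\
s\,H''R&=-2\partial_s^2R+4H_1H_2R-(s+2d)\,H'R,\\
s\,H'^2R&=32H'R-(s+d)\,\partial_sH'R-H''R .
\end{align*}
They follow from homogeneity and from the Virasoro constraints for $\sigma_k$ \cite{WY}.
\end{rem}

\begin{rem}
As a check, take $g=3$ and the conditions $h^0(E)\ge3$, $h^0(E\eta)\ge1$. Theorem \ref{formula} gives a multiple of $4\lambda-\frac12\delta_0'-\frac34\delta_0^{\rm ram}$. This is the class found in \cite{FL} for the divisor $\eta\in C-C$.
\end{rem}

\subsection{The canonical class}

We can now prove Theorem \ref{main}. By \cite{FL}, pluricanonical forms on $\Rb_{12}$ extend to a resolution, and
$$K_{\Rb_{12}}=13\lambda-2\delta_0'-2\delta_0''-3\delta_0^{\rm ram}-\sum k_\Delta\Delta .$$
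The sum runs over the divisors of reducible curves, with $k_\Delta=3$ if one component is elliptic and $k_\Delta=2$ otherwise. We have to show that this class is big.

The Petri divisor on $\overline{\mathcal M}_{12}$ has slope $295/42$ \cite{EH2}. So by \eqref{class} the class
$$\frac1{97}\Bigl(\mathcal D+8\bigl(\tfrac{295}{42}\lambda-\delta\bigr)\Bigr)=a\lambda-2\delta_0'-3\delta_0^{\rm ram},\qquad a=12.88\ldots,$$
is represented by an effective $\Q$-divisor on $U$. Write its closure as
$$\overline{\mathcal D}=a\lambda-2\delta_0'-b''\delta_0''-3\delta_0^{\rm ram}-\sum b_\Delta\Delta .$$
It meets non-negatively any family of curves covering $\Delta_0''$ or one of the $\Delta$. Following \cite{FL}, we use Lefschetz pencils on K3 surfaces. In genus $i$ they have $\lambda=i+1$ and $6i+18$ nodal fibres. They contain the general curve for $2\le i\le6$ and for $i=11$ \cite{MM}.

Take a pencil of genus $11$, glue two base points, and let $\eta$ be the Wirtinger bundle. These families cover $\Delta_0''$, and have $\lambda=12$, $\delta_0'=84$, $\delta_0''=-2$. Hence $b''\ge84-6a>2$.

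For a divisor $\Delta$, move the component of genus $i\le6$ in a pencil, attaching it at a base point. Let $i\ge2$. If $\eta$ is trivial on this component, then
$$b_\Delta\ge2(6i+18)-13(i+1)>2.$$
If it is not, take all $4^i-1$ non-trivial choices. Over each nodal fibre, $4^{i-1}$ of them lie in $\Delta_0^{\rm ram}$, and $2\cdot4^{i-1}-1$ lie in $\Delta_0'\cup\Delta_0''$. Hence
$$b_\Delta\ge(6i+18)\,\frac{7\cdot4^{i-1}-2}{4^i-1}-13(i+1)\ge\frac{26}{15}(6i+18)-13(i+1)>2 .$$
For $i=1$, a pencil of plane cubics gives $b_\Delta\ge7$ in the same way.

Thus $K_{\Rb_{12}}$ is the sum of $(13-a)\lambda$, $\overline{\mathcal D}$, and an effective boundary divisor. Since $\lambda$ is big and $a<13$, the canonical class is big. \qed

\end{document}
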